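\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Fl}{{\rm Fl}}
\newcommand{\Rep}{{\rm Rep}}
\newcommand{\Newt}{{\rm Newt}}
\newcommand{\End}{{\rm End}}
\newcommand{\Mat}{{\rm Mat}}

\begin{document}

\title{Graded tensor invariants, saturation on normal varieties,\\ and the quantum plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the saturation theorem of Knutson--Tao and Derksen--Weyman holds on every normal variety that maps properly and equivariantly to a space of quiver representations and flags. It holds there in a graded form: stretching the weights by $N$ stretches the Newton polyhedron of the invariants by exactly $N$. As a consequence, we prove Kirillov's generalized saturation conjecture: the lowest degree of the parabolic Kostka polynomial of two partitions is a homogeneous piecewise linear function of the partitions. We also obtain saturation for the normalized module varieties of arbitrary finite-dimensional algebras, saturation for the $K$-types of the discrete series of ${\rm U}(p,q)$, and graded saturation with factor $2$ for the symplectic and orthogonal groups.
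\end{abstract}

\tableofcontents

\section{Introduction}

A saturation theorem says that an invariant which exists after the highest weights are stretched exists already before they are stretched. The classical theorems of this kind concern all configurations of flags, or all representations of a quiver. In this paper we show that for general linear groups one may replace the space of all configurations by any normal subvariety, and may keep track of degrees as well.

All varieties are over $\C$. We denote by $V_\lambda$ the irreducible representation of highest weight $\lambda$, and by $L_\lambda$ the line bundle on the flag variety with $H^0(L_\lambda)=V_\lambda^*$.

\subsection{Main results}

We prove one theorem on $q$-analogues of tensor multiplicities, a general theorem from which it follows, and an extension to other groups.

\subsubsection{Generalized saturation}

Let $\Psi$ be a \emph{root ideal} of $\GL_n$, that is, a set of positive roots whose root spaces span an ideal $\mathfrak n_\Psi$ of the Borel subalgebra. Write
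\[
\prod_{\alpha\in\Psi}(1-qe^\alpha)^{-1}=\sum_\gamma P_\Psi(\gamma;q)\,e^\gamma .
\]
For dominant weights $\lambda,\mu$ we set
\begin{equation}\label{kostka}
K^\Psi_{\lambda\mu}(q):=\sum_{w\in S_n}{\rm sgn}(w)\,P_\Psi\big(w(\lambda+\rho)-(\mu+\rho);q\big).
\end{equation}
If $\Psi$ contains all positive roots, these are the Kostka--Foulkes polynomials. If $\mathfrak n_\Psi$ is the nilradical of a parabolic subalgebra, they are the \emph{parabolic Kostka polynomials} \cite{SW,Ki}. For a maximal parabolic subalgebra one gets a power of $q$ times a Littlewood--Richardson coefficient, and every such coefficient occurs. In general they are the Schur coefficients of the Catalan functions \cite{BMP}.

When $K^\Psi_{\lambda\mu}\neq0$, let $a(\lambda,\mu)$ and $c(\lambda,\mu)$ be the lowest and the highest power of $q$ that occur in it. Kirillov \cite{Ki} conjectured that for parabolic Kostka polynomials the function $a$ is homogeneous and piecewise linear. He called this the \emph{generalized saturation conjecture}. Our first theorem proves it, for all root ideals.

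\begin{theorem}\label{thm.kostka}
Let $\Psi$ be a root ideal, let $\lambda,\mu$ be dominant weights of $\GL_n$, and let $N\geq1$. Then $K^\Psi_{\lambda\mu}\neq0$ if and only if $K^\Psi_{N\lambda,N\mu}\neq0$, and in this case
\[
a(N\lambda,N\mu)=N\,a(\lambda,\mu),\qquad c(N\lambda,N\mu)=N\,c(\lambda,\mu).
\]
The pairs with $K^\Psi_{\lambda\mu}\neq 0$ are the lattice points of a rational polyhedral cone. On this cone $a$ is convex and piecewise linear, and $c$ is concave and piecewise linear.
\end{theorem}

Theorem \ref{thm.kostka} is proved in Section \ref{sec.kostka}. The highest degree, and the case of sequences of rectangles, are already discussed in \cite{Ki}. The hypothesis that $\mu$ is dominant cannot be dropped, and the intermediate degrees are not saturated (Example \ref{ex.sharp}). A saturation conjecture of Kirillov for Schubert coefficients is false \cite{PR}.

\subsubsection{Saturation on normal varieties}\label{sec.setting}

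Let $Q=(Q_0,Q_1)$ be a finite quiver; oriented cycles are allowed. Fix a nonzero finite-dimensional vector space $V_i$ at each vertex. Let $\Rep(Q)$ be the space of representations of $Q$ on these spaces, and let $G=\prod_i\GL(V_i)$. Choose vertices $i_1,\ldots,i_s$, where $s\geq0$ and repetitions are allowed, and set
\[
Y:=\Rep(Q)\times \Fl(V_{i_1})\times\cdots\times\Fl(V_{i_s}).
\]
We call a $G$-equivariant line bundle on $Y$ \emph{dominant} if it is the twist of $L_{\lambda_1}\boxtimes\cdots\boxtimes L_{\lambda_s}$ by a character of $G$, with all $\lambda_j$ dominant. Let $T$ be a torus that rescales the arrows, through a homomorphism $T\to(\C^*)^{Q_1}$.

Let $X$ be an irreducible variety with an action of $G\times T$ and an equivariant morphism to $Y$. We denote the pull-back of $L$ to $X$ by the same letter. The space $H^0(X,L)^G$ is graded by the characters of $T$. Let $\Newt(X,L)$ be the convex hull of the degrees that occur in it. This set is empty when there are no invariants.

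\begin{theorem}\label{thm.normal}
Suppose that $X$ is normal and that $X\to Y$ is proper. For every dominant line bundle $L$ and every $N\geq1$,
\[
\Newt(X,L^N)=N\cdot\Newt(X,L).
\]
In particular, if $H^0(X,L^N)^G\neq0$ then $H^0(X,L)^G\neq0$.
\end{theorem}

Theorem \ref{thm.normal} is proved in Section \ref{sec.normal}. For $X=Y$ and trivial $T$ it contains the theorems of Knutson--Tao \cite{KT} and Derksen--Weyman \cite{DW}, neither of which is used in the proof. For orbit closures in $\Rep(Q)$, the connection between normality and saturation appears in the work of Chindris \cite{Ch}. Normality cannot be omitted (Example \ref{ex.skew}).

\subsubsection{Other groups}

Kapovich and Millson found a saturation factor for the tensor invariants of every semisimple group \cite{KM}, and conjectured that it is $1$ in the simply-laced case \cite{KM2}. Their conjecture was recently proved for ${\rm Spin}(2n)$ \cite{OAI}. We do not settle it for the exceptional groups. The factor $2$ for the symplectic and orthogonal groups is due to Belkale--Kumar \cite{BK} and Sam \cite{Sam}. Hong and Shen \cite{HS} showed that saturation passes along a Dynkin automorphism at the cost of a small factor, and obtained the factor $2$ for ${\rm Spin}(2n+1)$.

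Theorem \ref{thm.normal} passes to subgroups in a similar way. Let $H$ be a connected semisimple group with Lie algebra $\mathfrak h$ and Borel subgroup $B_H$. Let $V$ be a representation of $H$ with finite kernel. For a cocharacter $\lambda$ we set
\[
\kappa(\lambda):=\sum_\chi\langle\lambda,\chi\rangle\,\chi ,
\]
where $\chi$ runs over the weights of $V$ with multiplicity. Let $Y_H=\mathfrak h^m\times(H/B_H)^s$, and let $T$ be a torus that rescales the copies of $\mathfrak h$. We define $\Newt$ as before, using $H$-invariants.

\begin{theorem}\label{thm.other}
Let $X$ be an irreducible normal $(H\times T)$-variety with a proper equivariant morphism to $Y_H$. Let $L=L_{\kappa(\lambda_1)}\boxtimes\cdots\boxtimes L_{\kappa(\lambda_s)}$, where the $\lambda_j$ are dominant cocharacters. Then $\Newt(X,L^N)=N\cdot\Newt(X,L)$ for every $N\geq1$.
\end{theorem}

Theorem \ref{thm.other} is proved in Section \ref{sec.normal}. Let $m_\lambda^\mu(q)$ be Lusztig's $q$-analogue of weight multiplicity. It is given by \eqref{kostka} with the Weyl group and all the positive roots of $H$. Denote its lowest degree by $a_H(\lambda,\mu)$.

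\begin{corollary}\label{cor.lusztig}
Let $k=2$ for ${\rm Sp}(2n)$ and ${\rm SO}(n)$, and let $k=2h$ for a simply-laced simple group of Coxeter number $h$. If $\lambda,\mu$ are dominant weights of the group and $m_{k\lambda}^{k\mu}\neq0$, then $a_H(Nk\lambda,Nk\mu)=N\,a_H(k\lambda,k\mu)$ for all $N\geq1$.
\end{corollary}

\begin{proof}
In the first case take the standard representation for $V$. In the second case take the adjoint group for $H$, and $V=\mathfrak h$. With the usual identification of weights and cocharacters, $\kappa(\lambda)=k\lambda$ in both cases. Let $\mathfrak n$ be the nilradical of ${\rm Lie}\,B_H$. By Broer's vanishing theorem \cite{Br}, for dominant $\mu$ the polynomial $m_\lambda^\mu(q)$ is the graded multiplicity of $V_\lambda^*$ in $H^0(H\times^{B_H}\mathfrak n,L_\mu)$. Now apply Theorem \ref{thm.other} to the smooth closed subvariety $(H\times^{B_H}\mathfrak n)\times H/B_H$ of $\mathfrak h\times(H/B_H)^2$.
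\end{proof}

\subsection{Main methods}

We use two tools. The first is the theorem that the semi-invariants of a quiver are spanned by determinants \cite{DW,DZ,SV}. The second is the quantum plane at a primitive $N$-th root of unity, whose ring of fractions is a division algebra of degree $N$.

Division algebras have been used in this subject to control ranks and degrees. Ivanyos, Qiao and Subrahmanyam \cite{IQS} use cyclic division algebras to show that the rank of the $N$-th blow-up of a matrix space is divisible by $N$. Hirai \cite{Hi} studies the degree of the Dieudonn\'e determinant of a matrix in non-commuting variables, and Kielak \cite{Kie} studies the Newton polytopes of such determinants. We use the extreme \emph{coefficient} of a determinant, in addition to its extreme degree. This coefficient is the source of the new invariant.

\subsection{Strategies}

Suppose that $L^N$ has a nonzero invariant section on $X$. After replacing $N$ by a multiple, we may assume that the section comes from $Y$ (Section \ref{sec.integral}). We encode the flags as additional arms of the quiver (Section \ref{sec.flags}). The section is then a linear combination of determinants built from $N\times N$ blocks.

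Next we expand the blocks in the clock and shift matrices, and mark these two matrices by variables $x$ and $y$. The determinant becomes a polynomial in $x,y$, all of whose coefficients are invariant sections of $L^N$. It is also a determinant over the quantum plane. This forces its lowest coefficient to be an $N$-th power in the function field (Proposition \ref{prop.root}). By normality the $N$-th root is regular, and it is the required section of $L$. A third variable records the degree.

\subsection{Other applications}

The first application concerns quivers with relations.

\begin{proposition}\label{prop.algebra}
Let $A=\C Q/I$, and let $X$ be the normalization of an irreducible component of a variety of $A$-modules of fixed dimension vector. If $X$ has a nonzero semi-invariant of weight $N\theta$, then it has one of weight $\theta$. In particular, the semigroup of weights of a normal component is saturated.
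\end{proposition}

\begin{proof}
The group $G$ is connected, so it preserves the component and acts on $X$. The morphism $X\to\Rep(Q)$ is finite. Apply Theorem \ref{thm.normal} with $s=0$.
\end{proof}

The second application concerns the real group ${\rm U}(p,q)$. Let $K=\GL_p\times\GL_q$ be the complexification of its maximal compact subgroup. Fix a system of positive roots for the compact Cartan subgroup.

\begin{proposition}\label{prop.discrete}
There is a rational polyhedral cone $\mathcal C$ with the following property. Let $\pi$ be a discrete series representation of ${\rm U}(p,q)$ whose Harish-Chandra parameter is dominant for the chosen system, and let $\mu$ be its Blattner parameter. Then the $K$-type of highest weight $\nu$ occurs in $\pi$ if and only if $(\mu,\nu)\in\mathcal C$.
\end{proposition}

Thus the $K$-spectrum of $\pi$ consists of all the lattice points of a convex polyhedron. Proposition \ref{prop.discrete} is proved in Section \ref{sec.discrete}.

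\section{Basics of quivers and flags}

\subsection{Determinantal semi-invariants}

We keep the notation of Section \ref{sec.setting}. For an arrow or a path $p$, we write $t(p)$ for its tail and $h(p)$ for its head. Paths of length zero are allowed. A representation $W$ gives a linear map $W(p):V_{t(p)}\to V_{h(p)}$.

For $\theta\in\Z^{Q_0}$, a \emph{semi-invariant of weight $\theta$} is a polynomial $f$ on $\Rep(Q)$ such that
\[
f(g\cdot W)=\prod_i\det(g_i)^{\theta_i}\,f(W),\qquad g\in G.
\]
Let $\mathbf m,\mathbf n\in\Z_{\geq0}^{Q_0}$ satisfy $\sum m_i\dim V_i=\sum n_i\dim V_i$. For each path $p$ choose a complex matrix $A_p$ of size $n_{h(p)}\times m_{t(p)}$, with almost all $A_p$ zero. We get a map
\begin{equation}\label{detmap}
\sum_pA_p\otimes W(p):\ \bigoplus_i\C^{m_i}\otimes V_i\longrightarrow\bigoplus_i\C^{n_i}\otimes V_i .
\end{equation}
Its determinant is a semi-invariant of weight $\mathbf n-\mathbf m$.

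\begin{theorem}[\cite{SV,DZ}]\label{thm.span}
For every finite quiver, the semi-invariants of weight $\theta$ are spanned by the determinants of the maps \eqref{detmap} with $\mathbf n-\mathbf m=\theta$.
\end{theorem}

A function $\ell:Q_1\to\Z$ defines a grading of $\C[\Rep(Q)]$, in which the entries of $W(b)$ have degree $\ell(b)$ for each arrow $b$. We extend $\ell$ additively to paths. The component of degree $e$ of the determinant of \eqref{detmap} is the coefficient of $u^e$ in
\begin{equation}\label{gradeddet}
\det\Big(\sum_pu^{\ell(p)}A_p\otimes W(p)\Big).
\end{equation}

\subsection{Flags as arms}\label{sec.flags}

For each factor $\Fl(V)$ of $Y$, attach to the corresponding vertex an arm
\[
\C^1\to\C^2\to\cdots\to\C^{\dim V-1}\to V .
\]
Denote the enlarged quiver by $\widehat Q$. Its group is $G\times G'$, where $G'$ is the product of the general linear groups at the new vertices. The torus $T$ acts trivially on the new arrows.

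Let $\widehat Y\subset\Rep(\widehat Q)$ be the open set on which all new arrows are injective. Taking images gives a principal $G'$-bundle $\widehat Y\to Y$. For a variety $X$ over $Y$ we set $\widehat X:=X\times_Y\widehat Y$. If $X$ is normal and irreducible, then so is $\widehat X$.

\begin{lemma}\label{lem.arms}
Let $L$ be a dominant line bundle. There is a character $\theta$ of $G\times G'$ with the following properties, for every $N\geq 0$.
\begin{enumerate}
\item Let $H\to G$ be a homomorphism, and let $X\to Y$ be $H$-equivariant. Then $H^0(X,L^N)^H$ is the space of regular functions on $\widehat X$ that transform under $H\times G'$ by the $N$-th power of $\theta$.
\item The functions that correspond to $H^0(Y,L^N)^G$ extend to polynomials on $\Rep(\widehat Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one arm, and put $n=\dim V$. Let $\beta_k:\C^k\to V$ be the composite map, with image $F_k$. We have
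\[
L_\lambda=(\det V)^{-\lambda_n}\otimes\bigotimes_{k<n}(\det F_k)^{-(\lambda_k-\lambda_{k+1})}.
\]
On $\widehat Y$ the bundle $\det F_k$ is trivialized by $\wedge^k\beta_k$. Hence the pull-back of $L$ is the trivial bundle twisted by a character, which gives (1). For dominant $\lambda$, the sections of $L_\lambda$ are spanned by products of maximal minors of the maps $\beta_k$. This gives (2).
\end{proof}

\section{Determinants over the quantum plane}

In this section $N$ is a positive integer, $\zeta\in\C$ is a primitive $N$-th root of unity, and $\Bbbk$ is any field containing $\C$.

\subsection{A division algebra}

Let $C,S\in\Mat_N(\C)$ be the clock and shift matrices:
\[
Ce_r=\zeta^re_r,\qquad Se_r=e_{r+1},\qquad r\in\Z/N.
\]
They satisfy $CS=\zeta SC$ and $C^N=S^N=1$. The matrices $C^iS^j$ with $0\leq i,j<N$ form a basis of $\Mat_N(\C)$.

Let $u,x,y$ be commuting variables. The matrices $xC$ and $yS$ generate a quantum plane. Put $F=\Bbbk(u,x^N,y^N)$ and
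\[
D:=\bigoplus_{0\leq i,j<N}F\cdot x^iy^jC^iS^j\ \subset\ \Mat_N\big(\Bbbk(u,x,y)\big).
\]
This is an $F$-algebra of dimension $N^2$.

We order the monomials $u^kx^iy^j$ lexicographically by $(k,i,j)$. The lowest term of a nonzero rational function is defined as the quotient of the lowest terms of its numerator and denominator. It is multiplicative. Let $\mathcal P$ be the group of nonzero rational functions whose lowest term has the form
\[
\varphi^N\,u^{Nk}x^iy^j,\qquad \varphi\in\Bbbk^*,\quad k,i,j\in\Z .
\]
It contains $\C^*$ and all $N$-th powers.

\begin{lemma}\label{lem.det}
The algebra $D$ is a division algebra. Let $M$ be an $r\times r$ matrix over $D$, regarded as an $rN\times rN$ matrix over $\Bbbk(u,x,y)$. Then $\det M$ is either zero or an element of $\mathcal P$.
\end{lemma}

\begin{proof}
Let $\delta\in D$ be nonzero. We show that $\det\delta\in\mathcal P$. Multiplying $\delta$ by an element of $F^*$ multiplies its determinant by an $N$-th power. So we may assume that
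\[
\delta=\sum_{k,i,j\geq0}\varphi_{kij}\,u^kx^iy^j\,C^iS^j,\qquad\varphi_{kij}\in\Bbbk .
\]
Let $(k,i,j)$ be the lowest index with $\varphi_{kij}\neq0$. The matrix $C^iS^j$ is invertible, so the lowest term of $\det\delta$ is
\[
\det(C^iS^j)\,\varphi_{kij}^N\,u^{Nk}x^{Ni}y^{Nj}.
\]
Hence $\det\delta\in\mathcal P$. In particular $D$ has no zero divisors. Being finite-dimensional over $F$, it is a division algebra.

Over a division algebra, a square matrix can be made diagonal by repeatedly adding a multiple of one row to another row, or of one column to another column. These operations multiply $M$ by unipotent block matrices, so they do not change $\det M$. For a diagonal matrix, $\det M$ is the product of the determinants of its diagonal entries. The lemma follows.
\end{proof}

\subsection{Extraction of roots}

The next proposition is the main technical result. Here $Q$ is any finite quiver, and degrees refer to a function $\ell:Q_1\to\Z$.

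\begin{proposition}\label{prop.root}
Let $W$ be a $\Bbbk$-point of $\Rep(Q)$. Let $f$ be a semi-invariant of weight $N\theta$, homogeneous of degree $e$, with $f(W)\neq0$. Then there is a semi-invariant $g$ of weight $N\theta$ such that
\begin{enumerate}
\item $g$ is homogeneous of degree $Ne'$, for an integer $e'$ with $Ne'\leq e$;
\item $g(W)$ is a nonzero $N$-th power in $\Bbbk$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{thm.span}, there are matrices $A_p$ with $\mathbf n-\mathbf m=N\theta$ such that the coefficient of $u^e$ in \eqref{gradeddet} does not vanish at $W$. Adding identity maps $V_i\to V_i$ to \eqref{detmap} changes the determinant at most by a sign. So we may assume that every $m_i$ is divisible by $N$. Then so is every $n_i$.

Cut each $A_p$ into blocks of size $N\times N$. Write each block as $\sum c_{ij}C^iS^j$ with $0\leq i,j<N$, and replace it by $\sum c_{ij}\,x^iy^jC^iS^j$. We obtain matrices $A_p(x,y)$ with $A_p(1,1)=A_p$. For a variable representation $W'$, expand
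\[
\det\Big(\sum_pu^{\ell(p)}A_p(x,y)\otimes W'(p)\Big)=\sum_{k,i,j}g_{kij}(W')\,u^kx^iy^j .
\]
Each $g_{kij}$ is a semi-invariant of weight $N\theta$, homogeneous of degree $k$. Setting $x=y=1$ shows that $g_{eij}(W)\neq0$ for some $i,j$.

Let $(k,i,j)$ be the lowest index with $g_{kij}(W)\neq0$. Then $k\leq e$. At $W'=W$, all the $N\times N$ blocks of the matrix on the left belong to $D$. By Lemma \ref{lem.det}, $k$ is divisible by $N$ and $g_{kij}(W)$ is an $N$-th power. We take $g=g_{kij}$.
\end{proof}

\section{Integrality of invariants}\label{sec.integral}

Proposition \ref{prop.root} applies to invariants that are defined on all of $Y$. In this section we compare them with the invariants on $X$.

\subsection{Proper morphisms}

Let $H\to G$ be a homomorphism from a connected reductive group. Let $X$ be an irreducible $(H\times T)$-variety with a proper equivariant morphism to $Y$. For a dominant line bundle $L$ we set
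\[
R_X:=\bigoplus_{N\geq0}H^0(X,L^N)^H,\qquad R_Y:=\bigoplus_{N\geq0}H^0(Y,L^N)^G .
\]
Let $U_L$ be the dual of the space of sections of $L$ on the product of the flag varieties.

\begin{lemma}\label{lem.finite}
Let $L_1,\ldots,L_r$ be dominant line bundles. The ring
\[
\bigoplus_{N_1,\ldots,N_r\geq0}H^0(X,L_1^{N_1}\otimes\cdots\otimes L_r^{N_r})
\]
is a domain, and is finite over $\C[\Rep(Q)\times U_{L_1}\times\cdots\times U_{L_r}]$. Its subring of $H$-invariants is finitely generated. If $H=G$, then $R_X$ is integral over $R_Y$.
\end{lemma}

\begin{proof}
This is the ring of functions on the total space $E$ of $L_1^{-1}\oplus\cdots\oplus L_r^{-1}$ over $X$, which is irreducible. The $L_j$ are globally generated, so $E$ is closed in $X\times\prod U_{L_j}$. Since $X$ is proper over $\Rep(Q)$, the variety $E$ is proper over $\Rep(Q)\times\prod U_{L_j}$. This gives finiteness. Finite generation of the invariants is Hilbert's theorem.

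If $H=G$, we take $r=1$ and pass to invariants. We find that $R_X$ is finite over $\C[\Rep(Q)\times U_L]^G$, which acts through $R_Y$.
\end{proof}

\subsection{Semisimple subgroups}\label{sec.subgroup}

Now consider the setting of Theorem \ref{thm.other}. Let $Q$ be the quiver with one vertex and $m$ loops, so that $G=\GL(V)$ and $Y=\End(V)^m\times\Fl(V)^s$. We regard $\mathfrak h$ as a subalgebra of $\End(V)$. Let $H_c$ be a compact form of $H$ adapted to the maximal torus, and fix an $H_c$-invariant Hermitian form on $V$.

For each $j$, choose an orthonormal basis of weight vectors of $V$, with weights $\chi_1,\chi_2,\ldots$. Order it so that $B_H$ is upper triangular and the sequence
\[
\lambda_j^V:=(\langle\lambda_j,\chi_1\rangle,\langle\lambda_j,\chi_2\rangle,\ldots)
\]
is weakly decreasing. This is possible because $\lambda_j$ is dominant. The basis defines an $H$-equivariant morphism $H/B_H\to\Fl(V)$, under which $L_{\lambda_j^V}$ pulls back to $L_{\kappa(\lambda_j)}$. We get a proper morphism $Y_H\to Y$. The bundle $L$ of Theorem \ref{thm.other} is the pull-back of the dominant bundle $L_{\lambda_1^V}\boxtimes\cdots\boxtimes L_{\lambda_s^V}$, which we also call $L$.

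\begin{lemma}\label{lem.kempfness}
In this setting $R_X$ is integral over $R_Y$.
\end{lemma}

\begin{proof}
We have $U_L=\bigotimes_jV_{\lambda_j^V}$. Let $v_j\in V_{\lambda_j^V}$ be a unit highest weight vector for the $j$-th basis. Inside $\mathcal U:=\End(V)^m\oplus U_L$ consider the closed $H$-stable cone
\[
Z:=\mathfrak h^m\times\{\,t\cdot k_1v_1\otimes\cdots\otimes k_sv_s\ :\ t\in\C,\ k_j\in H_c\,\}.
\]
The morphism $E\to\mathcal U$ in the proof of Lemma \ref{lem.finite} lands in $Z$. So $R_X$ is finite over $\C[Z]^H$, and it suffices to show that $\C[Z]^H$ is finite over $\C[\mathcal U]^G$. By Hilbert's criterion, it is enough to prove that a point $z\in Z$ outside the null cone of $H$ is outside the null cone of $G$.

Let $z_0=(x_1,\ldots,x_m,v)$ be a vector of minimal length in the closure of $Hz$. It is nonzero and lies in $Z$, so $v=t\cdot k_1v_1\otimes\cdots\otimes k_sv_s$. For every Hermitian $\xi\in\End(V)$,
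\[
\frac12\frac{d}{d\tau}\Big|_{\tau=0}\|e^{\tau\xi}z_0\|^2={\rm tr}(\xi M),\qquad
M:=\sum_i[x_i,x_i^*]+\|v\|^2\sum_jk_j\lambda_jk_j^{-1}.
\]
Here the cocharacter $\lambda_j$ is viewed as an element of $\mathfrak h$. The operator $M$ is Hermitian and belongs to $\mathfrak h$. By minimality, the derivative vanishes for $\xi=M$. Hence $M=0$, and the derivative vanishes for all $\xi$.

By the Kempf--Ness theorem \cite{KN}, the orbit $Gz_0$ is closed. It is nonzero and lies in the closure of $Gz$. So $z$ is not in the null cone of $G$.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorems \ref{thm.normal} and \ref{thm.other}}\label{sec.normal}

We treat both theorems at once, with $H=G$ in the first one. By Lemmas \ref{lem.finite} and \ref{lem.kempfness}, $R_X$ is a finitely generated domain, integral over $R_Y$.

Taking $N$-th powers gives $N\cdot\Newt(X,L)\subset\Newt(X,L^N)$. The space $H^0(X,L)^H$ is a finitely generated torsion-free module over the finitely generated domain $H^0(X,\mathcal O)^H$. So $\Newt(X,L)$ is empty or is a rational polyhedron. To get the opposite inclusion, it is therefore enough to prove the following statement.

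\begin{itemize}
\item Let $f\in H^0(X,L^N)^H$ be nonzero of degree $\chi$, and let $\ell$ be a cocharacter of $T$. Then $H^0(X,L)^H$ has a nonzero element of some degree $\chi'$ with $N\langle\ell,\chi'\rangle\leq\langle\ell,\chi\rangle$.
\end{itemize}

Choose an equation $f^r+f_1f^{r-1}+\cdots+f_r=0$ with coefficients in $R_Y$. By passing to homogeneous components, we may assume that $f_j\in H^0(Y,L^{jN})^G$ and that it has degree $j\chi$. Since $f^r\neq0$, some $f_j$ has nonzero pull-back to $X$. We replace $(f,N,\chi)$ by $(f_j,jN,j\chi)$, which does not change the required inequality. So we may assume that $f$ comes from $Y$.

By Lemma \ref{lem.arms}, $f$ is a semi-invariant of weight $N\theta$ on $\Rep(\widehat Q)$. The cocharacter $\ell$ assigns integers to the arrows of $\widehat Q$, and $f$ has degree $\langle\ell,\chi\rangle$ for the resulting grading. Let $\Bbbk$ be the function field of $\widehat X$. The morphism $\widehat X\to\Rep(\widehat Q)$ defines a $\Bbbk$-point $W$ with $f(W)\neq0$.

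Proposition \ref{prop.root} gives a semi-invariant $g$ of weight $N\theta$ and degree $Ne'\leq\langle\ell,\chi\rangle$, together with an element $\varphi\in\Bbbk^*$ such that
\[
\varphi^N=g|_{\widehat X}.
\]
Since $\widehat X$ is normal, $\varphi$ is a regular function.

Let $\Gamma=H\times G'\times\C^*$, where $\C^*$ acts through $\ell$. Let $\psi$ be the character of $\Gamma$ given by $\theta$ and $e'$. The rational function $\varphi(\gamma z)/\big(\psi(\gamma)\varphi(z)\big)$ on the irreducible variety $\Gamma\times\widehat X$ has $N$-th power $1$. So it is constant, and its value at $\gamma=1$ shows that it equals $1$.

By Lemma \ref{lem.arms}, $\varphi$ is a nonzero element of $H^0(X,L)^H$. Any nonzero $T$-homogeneous component of $\varphi$ has a degree $\chi'$ with $\langle\ell,\chi'\rangle=e'$. This proves the statement, and with it Theorems \ref{thm.normal} and \ref{thm.other}.

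\begin{example}\label{ex.skew}
Let $Q$ have two vertices and three parallel arrows, with both spaces of dimension $3$. Let $W=(W_1,W_2,W_3)$ be a basis of the skew-symmetric matrices, and let $X$ be its orbit closure. The semi-invariants of weight $\theta=(-1,1)$ are spanned by the coefficients of $\det\sum t_iW_i$, and these vanish on $X$. On the other hand
\[
\det\begin{pmatrix}0&1&C\\-1&0&S\\-C&-S&0\end{pmatrix}=\pm\det(CS-SC)\neq0\qquad\text{for }N=2.
\]
So a semi-invariant of weight $2\theta$ is nonzero on $X$. Thus Theorem \ref{thm.normal} fails for this non-normal variety.
\end{example}

\subsection{Proof of Theorem \ref{thm.kostka}}\label{sec.kostka}

Let $G=\GL_n$, and let $X_\Psi:=G\times^B\mathfrak n_\Psi$. This is a smooth closed subvariety of $\End(\C^n)\times\Fl(\C^n)$. The torus $T=\C^*$ rescales the first factor. We use the following vanishing theorem, which is due to Broer \cite{Br} when $\Psi$ contains all positive roots.

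\begin{theorem}[Kato \cite{Ka}]
If $\Psi$ is a root ideal and $\mu$ is dominant, then $H^i(X_\Psi,L_\mu)=0$ for all $i>0$.
\end{theorem}

The part of degree $k$ of $H^*(X_\Psi,L_\mu)$ is $H^*(G/B,{\rm Sym}^k(\mathfrak n_\Psi^*)\otimes L_\mu)$. This bundle is filtered by the line bundles $L_{\mu+\gamma}$, where $\gamma$ is a sum of $k$ roots of $\Psi$. By Bott's theorem, \eqref{kostka} is the graded multiplicity of $V_\lambda^*$ in the Euler characteristic. Put
\[
X:=X_\Psi\times\Fl(\C^n),\qquad L:=L_\mu\boxtimes L_{\lambda^*},
\]
where $\lambda^*=-w_0\lambda$. By the vanishing theorem, $K^\Psi_{N\lambda,N\mu}(q)$ is the graded dimension of $H^0(X,L^N)^G$. Hence $\Newt(X,L^N)$ is the interval $[a(N\lambda,N\mu),c(N\lambda,N\mu)]$, or is empty if the polynomial is zero. The first two assertions now follow from Theorem \ref{thm.normal}, applied to the quiver with one loop.

Let $\Sigma$ be the set of triples $(\lambda,\mu,k)$ such that $q^k$ occurs in $K^\Psi_{\lambda\mu}$. By Lemma \ref{lem.finite}, it is a finitely generated semigroup. So it spans a rational polyhedral cone. Every rational point of this cone has a multiple in $\Sigma$. By what we have just proved, the fiber of the cone over a lattice point $(\lambda,\mu)$ is nonempty exactly when $K^\Psi_{\lambda\mu}\neq0$, and it is then equal to $[a(\lambda,\mu),c(\lambda,\mu)]$. Thus $a$ and $c$ describe the lower and the upper boundary of a rational polyhedral cone. Theorem \ref{thm.kostka} is proved.

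\begin{example}\label{ex.sharp}
Let $\Psi$ consist of all positive roots.
\begin{enumerate}
\item For $n=2$, $\lambda=(N,N)$ and $\mu=(0,2N)$, formula \eqref{kostka} gives $q^N-q^{N-1}$. So the lowest degree is not homogeneous when $\mu$ is not dominant.
\item We have $K_{(2,2),(1^4)}=q^2+q^4$ and $K_{(4,4),(2^4)}=q^4+q^6+q^8$. So the semigroup $\Sigma$ itself is not saturated.
\item For ${\rm SO}(5)$, the representations of dimensions $5$ and $14$ have highest weights $\lambda$ and $2\lambda$, and $a_H(\lambda,0)=a_H(2\lambda,0)=2$. So the factor $2$ in Corollary \ref{cor.lusztig} cannot be replaced by $1$.
\end{enumerate}
\end{example}

\subsection{Proof of Proposition \ref{prop.discrete}}\label{sec.discrete}

The noncompact part of the complexified Lie algebra is
\[
\mathfrak p={\rm Hom}(\C^p,\C^q)\oplus{\rm Hom}(\C^q,\C^p).
\]
This is the representation space of an oriented cycle of length $2$, with group $K$. Let $B\subset K$ and $\mathfrak p^+\subset\mathfrak p$ correspond to the compact and the noncompact positive roots, and let $\rho_c$ and $\rho_n$ be their half-sums. The variety $X_0:=K\times^B\mathfrak p^+$ is smooth and closed in $\mathfrak p\times K/B$. Its canonical bundle is $\omega=L_{2\rho_n-2\rho_c}$.

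Let $\Lambda$ be the Harish-Chandra parameter of $\pi$. The Blattner parameter $\mu=\Lambda+\rho_n-\rho_c$ is dominant for $K$. By the Blattner formula \cite{HeS} and Bott's theorem, the multiplicity of $V_\nu$ in $\pi$ is the multiplicity of $V_\nu^*$ in the Euler characteristic of $L_\mu$ on $X_0$. Now
\[
L_\mu=\omega\otimes L_{(\Lambda-\rho)+2\rho_c},
\]
and the second factor is ample because $\Lambda-\rho$ is dominant. Since $X_0$ is projective over the affine space $\mathfrak p$, the relative Kodaira vanishing theorem shows that $L_\mu$ has no higher cohomology. So $V_\nu$ occurs in $\pi$ if and only if
\begin{equation}\label{ktypes}
H^0(X_0\times K/B,\ L_\mu\boxtimes L_{\nu^*})^K\neq0 .
\end{equation}
By Lemma \ref{lem.finite}, the pairs of $K$-dominant weights that satisfy \eqref{ktypes} form a finitely generated semigroup. By Theorem \ref{thm.normal}, it contains every lattice point of the cone $\mathcal C$ that it spans. Proposition \ref{prop.discrete} is proved.

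\end{document}
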